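\documentclass{amsart}
\usepackage{amssymb,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\K}{\mathfrak K}
\newcommand{\A}{\mathcal A_2}
\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\R}{\mathbb R}
\newcommand{\bb}{\mathbf b}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Two weight $T1$ without side conditions]{The two weight $T1$ theorem for Calder\'on--Zygmund operators without side conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

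\begin{abstract}
Let $u$ and $v$ be positive Borel measures on a space of homogeneous type, possibly with common point masses. We show that a Calder\'on--Zygmund operator maps $L^2(u)$ to $L^2(v)$ as soon as a Poisson $A_2$ condition and the two cube testing conditions hold. No pivotal or energy condition is needed. For smooth kernels on $\R^n$ the weaker, reproducing $A_2$ condition suffices. This proves the Nazarov--Treil--Volberg conjecture for the Riesz transforms in every dimension and for the Cauchy transform. For H\"older kernels, an example shows that our Poisson tail is sharp.
\end{abstract}
\maketitle

\section{Introduction and Statement of Main Results}

Following Sawyer's work on positive operators \cite{S}, Nazarov, Treil and Volberg conjectured that the two weight inequality for a singular integral is decided by an $A_2$ condition with tails and by testing on indicators of cubes. They proved this for the Hilbert transform under a pivotal side condition \cite{NTV,V}, which is not necessary \cite{LSU}. The conjecture for the Hilbert transform was settled by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU} and Lacey \cite{L}, and with common point masses by Hyt\"onen \cite{H}.

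Those proofs derive an energy condition from the monotonicity of $1/x$. For general kernels on $\R^n$, Sawyer, Shen and Uriarte-Tuero \cite{SSU1,SSU2} assume energy as a side condition, and it can fail for a bounded elliptic operator \cite{SSU3}. Characterizations for Riesz transforms have so far restricted the measures. Lacey and Wick \cite{LW} treat weights of uniformly full dimension. Most recently, Li, Shen, Sawyer and Wick \cite{LSSW} treat the case where one measure lives on a $C^{1,\mathrm{Dini}}$ curve. On spaces of homogeneous type, Duong, Li, Sawyer, Vempati, Wick and Yang \cite{DLSVWY} assume the pivotal condition. Our aim is to remove these hypotheses.

Let $(X,d,\mu)$ be a space of homogeneous type, with $d$ Borel measurable and quasi-triangle constant $A_0$. Fix a Borel function $\lambda(x,t)>0$, nondecreasing in $t$, such that $\lambda(x,2t)\le C\lambda(y,t)$ whenever $d(x,y)\le t$. The standard choice is $\lambda(x,t)=\mu(B(x,t))$. Other choices give fractional operators.

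\begin{definition}
A \emph{Calder\'on--Zygmund kernel of smoothness} $\kappa>0$ satisfies $|\K(x,y)|\le C/\lambda(x,d(x,y))$ and, when $d(x,x')\le d(x,y)/(2A_0)$,
\[
|\K(x,y)-\K(x',y)|+|\K(y,x)-\K(y,x')|\le\Big(\frac{d(x,x')}{d(x,y)}\Big)^\kappa\frac C{\lambda(x,d(x,y))}.
\]
\end{definition}

Let $u,v$ be positive Borel measures, finite on balls. A \emph{cube} is a member of one of the dyadic systems of Section \ref{s:pre}. In $\R^n$ it is a half-open cube with sides parallel to the axes. A cube $Q$ has centre $x_Q$ and side length $l(Q)$, and we put $\lambda(Q)=\lambda(x_Q,l(Q))$. Let $T_{a,b}$ have kernel $\K\,1_{a<d(x,y)<b}$. Define $\N$ and $\T$ as the best constants, uniform in $0<a<b<\infty$ and in $Q$, in
\begin{gather*}
\|T_{a,b}(fu)\|_{L^2(v)}\le\N\|f\|_{L^2(u)},\\
\int_Q|T_{a,b}(1_Qu)|^2dv\le\T^2u(Q),\qquad\int_Q|T_{a,b}^*(1_Qv)|^2du\le\T^2v(Q).
\end{gather*}
Clearly $\T\le\N$. With $\Lambda(x,t)=t^\kappa\lambda(x,t)$, the Poisson integral and the $A_2$ constant \emph{with tail} $\kappa$ are
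\[
K(Q,u)=\int_X\frac{l(Q)^\kappa\,du(y)}{\Lambda(x_Q,l(Q)+d(x_Q,y))},\qquad
\A^2=\sup_Q\frac{v(Q)K(Q,1_{Q^c}u)+u(Q)K(Q,1_{Q^c}v)}{\lambda(Q)}.
\]
The holes $1_{Q^c}$, introduced in \cite{H}, allow common point masses.

The main theorem of \cite{DLSVWY} is the bound $\N\lesssim\A+\T+\mathcal V$, where $\mathcal V$ is the pivotal constant, $\A$ has no holes, and there are no common point masses. (There the denominator $\lambda(Q)$ is written $l(Q)^n$, which is the same thing when $\mu$ is Ahlfors regular.) We show that $\mathcal V$ can be dropped.

\begin{theorem}\label{t:1}
Let $\K$ be a Calder\'on--Zygmund kernel of smoothness $\kappa$ on $X$, and let $\A$ have tail $\kappa$. Then $\N\lesssim\A+\T$ for all $u$ and $v$.
\end{theorem}

For an elliptic kernel of size $|x-y|^{-s}$ on $\R^n$, the condition that is necessary has tail $s$. When $s>1$ it is weaker than what Theorem \ref{t:1} requires. For smooth kernels it is still sufficient.

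\begin{theorem}\label{t:2}
Let $X=\R^n$, $s>0$ and $L=\lfloor s\rfloor+1$. Suppose that $\K$ is $C^L$ in each variable off the diagonal, with
\[
|\nabla_x^k\K(x,y)|+|\nabla_y^k\K(x,y)|\le C|x-y|^{-s-k},\qquad0\le k\le L.
\]
Define $\A$ with $\lambda(x,t)=t^s$ and $\kappa=s$, so that
\[
\A^2=\sup_Q\Big(v(Q)\int_{Q^c}\frac{du(y)}{(l(Q)+|y-x_Q|)^{2s}}+u(Q)\int_{Q^c}\frac{dv(y)}{(l(Q)+|y-x_Q|)^{2s}}\Big).
\]
Then $\N\lesssim\A+\T$ for all $u$ and $v$.
\end{theorem}

Without extra smoothness, the tail cannot be weakened at all.

\begin{theorem}\label{t:3}
Let $X=\R$, $\lambda(x,t)=t$ and $0<\kappa<\kappa'\le1$. If $\A$ has tail $\kappa'$, with or without holes, then $\N/(\A+\T)$ is unbounded over pairs of measures and kernels of smoothness $\kappa$ with uniformly bounded kernel constants and $L^2(dx)$ norms.
\end{theorem}

\begin{remark}
In $\R^n$ with $s>1$ we do not determine the least smoothness for which tail $s$ suffices.
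\end{remark}

The reductions by random grids, good cubes and surgery are those of Nazarov, Treil and Volberg; see \cite{V,LW,DLSVWY}. After them we stop when the normalized Poisson integral $l(Q)^{-\kappa}K(Q,u)$ doubles. These stopping cubes need not be sparse. However, between two of them $\A$ alone controls the pivotal sums, and across several of them there is geometric decay. For Theorem \ref{t:2} we first subtract Taylor polynomials. This costs a testing condition on polynomials, which we remove by induction on a dimension.

Implicit constants never depend on the measures or the truncations. Taking real and imaginary parts, we assume that all functions are real.

\section{Applications of the Main Theorems}

\subsection{Riesz and Cauchy transforms}
For $0<s\le n$ let $\mathbf R^s$ have the vector kernel $(x-y)/|x-y|^{s+1}$. Sawyer, Shen and Uriarte-Tuero \cite{SSU1,SSU2} proved that $\A\lesssim\N$ for $\mathbf R^s$ and arbitrary locally finite measures, with $\A$ as in Theorem \ref{t:2}. (Their truncations are averages of ours.) Applying Theorem \ref{t:2} to each component gives the following.

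\begin{corollary}
For $\mathbf R^s$ and all locally finite positive Borel measures on $\R^n$, we have $\N\approx\A+\T$.
\end{corollary}

The case $s=n$ is the classical Riesz transform, and $n=2$, $s=1$ is the Cauchy transform. The case $n=s=1$ recovers the theorem of \cite{LSSU,L,H} without using monotonicity.

\subsection{Other operators}
Theorem \ref{t:2} also applies to a single Riesz transform and to the Beurling transform. Theorem \ref{t:1} removes the pivotal hypothesis from the scalar examples of \cite[Section 2]{DLSVWY}, such as Bessel Riesz transforms, Szeg\H o projections and Riesz transforms on stratified groups.

\section{Preliminaries on Spaces of Homogeneous Type}\label{s:pre}

\subsection{Dyadic cubes and Haar projections}
By \cite[Theorems 5.1 and 5.6]{HK}, for small $\delta>0$ there is a random system $\D=\bigcup_{k\in\mathbb Z}\D_k$ of nested Borel partitions of $X$ with the following properties. Each $Q\in\D_k$ satisfies $B(x_Q,c_1\delta^k)\subset Q\subset B(x_Q,C_1\delta^k)$, and we put $l(Q)=\delta^k$. If $Q_k(x)\in\D_k$ is the cube containing $x$, then for some $\eta>0$,
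\begin{equation}\label{e:prob}
\mathbb P\big(\dist(x,Q_k(x)^c)\le\tau\delta^k\big)\lesssim\tau^\eta\qquad(x\in X,\ k\in\mathbb Z,\ \tau>0).
\end{equation}
In $\R^n$ we use the usual randomly shifted grid. Each cube has boundedly many children. For cubes of one system, $Q\subset N$ means that $Q$ is $N$ or a descendant of $N$, and $\hat Q$ is the parent of $Q$.

Write $f_Q$ for the $u$-average of $f$ on $Q$, with $f_Q=f_{\hat Q}$ if $u(Q)=0$. Let $E_kf=\sum_{Q\in\D_k}f_Q1_Q$ and $D_k=E_{k+1}-E_k$, and let $\Delta_Qf=1_QD_kf$ for $Q\in\D_k$. Then $f=E_{k_0}f+\sum_{k\ge k_0}D_kf$ orthogonally in $L^2(u)$. For $g\in L^2(v)$ we use an independent copy $\D'$, and write $E_k'$, $D_k'$, $\Delta_J$.

\subsection{Carleson embedding theorems}
A sequence $a_Q\ge0$ is \emph{Carleson} if $\sum_{Q\subset I}a_Q\lesssim u(I)$ for all $I$. In that case $\sum_Qa_Qf_Q^2\lesssim\|f\|_{L^2(u)}^2$. We also need the matrix version of Culiuc and Treil \cite{CT}, whose argument we recall in the form we use.

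A \emph{tree} is a finite family $\G\subset\D$ with a largest cube $S$, which contains the parent and the siblings of each of its other members. Suppose that each index $j$ in a finite set is attached to a subcube of $S$. Write $j\prec I$ if that subcube is contained in $I$. Let $\xi_j$ be linear functionals on a finite dimensional space $V$, and put
\[
M_I(p)=\sum_{j\prec I}|\xi_jp|^2,\qquad p\in V.
\]

\begin{lemma}\label{l:CT}
Let $\mathfrak q_R$, $R\in\G$, be nonnegative quadratic forms on $V$ with $\Sigma_I:=\sum_{R\subset I}\mathfrak q_R\le M_I$ for all $I\in\G$. Given $z\in\ell^2$, let $p_R$ minimize $\sum_{j\prec R}|z_j-\xi_jp|^2$. Then $\sum_R\mathfrak q_R(p_R)\le C_{\dim V}\|z\|^2$.
\end{lemma}

\begin{proof}
For $t\ge0$ let $p_I(t)$ minimize $\sum_{j\prec I}|z_j-\xi_jp|^2+t\Sigma_I(p)$, and call the minimum $\Psi_t(I)$. Then $\Psi_t(I)\ge t\mathfrak q_I(p_I(t))+\sum_{\hat N=I}\Psi_t(N)$ and $\Psi_t(S)\le\|z\|^2$. Hence $t\sum_I\mathfrak q_I(p_I(t))\le\|z\|^2$.

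On $V/\ker M_I$, diagonalize $\Sigma_I$ with respect to $M_I$, with eigenvalues $\theta_k\in[0,1]$. The coordinates of $p_I(t)$ are those of $p_I$ divided by $1+t\theta_k$. So $p_I(t)\prod_k(1+t\theta_k)$ is a polynomial in $t$ of degree less than $\dim V$. By Lagrange interpolation, $p_I$ is a combination of $p_I(1),\dots,p_I(\dim V)$ with bounded coefficients.
\end{proof}

\section{First Reduction in the Proof of the Two Weight Inequality}

We prove Theorems \ref{t:1} and \ref{t:2} together. We may assume that $u,v\ne0$ and, after multiplying $v$ by a constant, that $\A+\T\le1$.

\subsection{Truncations}
For every $t>0$,
\begin{equation}\label{e:ann}
\iint_{t\le d(x,y)\le2t}\frac{|f(y)g(x)|}{\lambda(x,d(x,y))}\,du(y)\,dv(x)\lesssim\|f\|_{L^2(u)}\|g\|_{L^2(v)}.
\end{equation}
Indeed, take a generation of cubes with side comparable to $t$ and diameter less than $t$. Each $Q$ interacts with boundedly many $Q'$. These are disjoint from $Q$, so $v(Q)u(Q')\lesssim\lambda(Q)^2$, and Cauchy--Schwarz gives \eqref{e:ann}.

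Fix $a<b$. By \eqref{e:ann} the norm $\N_0$ of $T_{a,b}$ is finite, and we must show $\N_0\lesssim1$. We first modify the cutoff. For Theorem \ref{t:2}, use a smooth cutoff, which preserves the kernel bounds. For Theorem \ref{t:1}, let $\chi_k(x,y)$ be the indicator of $\dist(Q'_k(x),Q_k(y))>\delta^k$, and use $\chi_k-\chi_{k'}$ with $\delta^k\approx a$ and $\delta^{k'}\approx b$. If $J\in\D'$ and $\dist(y,J)\ge C_0l(J)$ with $C_0$ large, then $\chi_k(\cdot,y)$ is constant on $J$. This holds by definition if $l(J)\le\delta^k$, and otherwise the value is $1$.

From now on $\K$ and $T$ denote the modified kernel and operator. The kernel has changed only where $d(x,y)\approx a$ or $d(x,y)\approx b$. So $\|T-T_{a,b}\|\lesssim1$ by \eqref{e:ann}, and $T$ has bounded testing constants. For $x\in J\in\D'$ and $\dist(y,J)\ge C_0l(J)$,
\begin{equation}\label{e:hold}
|\K(x,y)-\K(x_J,y)|\lesssim\Big(\frac{l(J)}{d(x,y)}\Big)^{\kappa_0}\frac1{\lambda(x,d(x,y))},
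\end{equation}
where $\kappa_0=\kappa$ in Theorem \ref{t:1} and $\kappa_0=1$ in Theorem \ref{t:2}. The same holds in the second variable for cubes of $\D$.

\subsection{The good and bad parts of functions}
Fix $\nu>0$ with $\Lambda(x,mt)\lesssim m^\nu\Lambda(x,t)$ for $m\ge1$. For $Q\in\D$ put
\[
\gamma(Q)=\frac{u(Q)}{l(Q)^\kappa\lambda(Q)},\qquad G(Q)=\sum_{N\supset Q}\gamma(N).
\]
Summing geometric series gives, for $Q\subset P$,
\begin{equation}\label{e:G}
G(P)\le G(Q)\lesssim\Big(\frac{l(P)}{l(Q)}\Big)^\nu G(P),\qquad G(Q)\lesssim\gamma(Q)+l(Q)^{-\kappa}K(Q,1_{Q^c}u)<\infty.
\end{equation}
Fix $0<\eps\le1/2$ with $\eps\nu\le\kappa/2$. In Theorem \ref{t:2} we also require $\eps':=\eps(s+L)\le\min(1/4,L-s)$. Let $r$ be a large integer.

\begin{definition}
Let $J\in\D_k'$, $Q_i=Q_i(x_J)\in\D_i$ and $J^*=Q_{k-r}$. Call $J$ \emph{good} if, for all $i\le k-r$,
\begin{gather}
\dist(J,Q_i^c)\ge l(J)^\eps l(Q_i)^{1-\eps},\label{e:g1}\\
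O_i:=\int_{Q_i^c}\frac{du(y)}{\Lambda(x_J,d(x_J,y))}\le r\,G(Q_i)^{1-\eps}G(J^*)^\eps.\label{e:g2}
\end{gather}
Good cubes of $\D$ are defined symmetrically, using $v$ and $\D'$.
\end{definition}

Condition \eqref{e:g1} is standard. Condition \eqref{e:g2} is what lets the tail equal the smoothness in Theorem \ref{t:1}.

\begin{lemma}\label{l:good}
The probability over $\D$ that $J$ is bad tends to $0$ as $r\to\infty$, uniformly in $J$ and $u$.
\end{lemma}

\begin{proof}
By \eqref{e:prob}, condition \eqref{e:g1} fails with probability $\lesssim\delta^{r\eps\eta}$. Put $x=x_J$ and $\Gamma_i=\int du(y)/\Lambda(x,\delta^i+d(x,y))$, which is not random. We claim that for $\Theta\ge1$,
\begin{equation}\label{e:dev}
\mathbb P(O_i>\Theta\Gamma_i)+\mathbb P(G(Q_i)<\Gamma_i/\Theta)\lesssim\Theta^{-\eta/\nu}.
\end{equation}
Let $0<\tau<1$. If $\dist(x,Q_i^c)>\tau\delta^i$, then $O_i\lesssim\tau^{-\nu}\Gamma_i$, which bounds the first term. For the second, let $m(y)$ be the largest $m$ with $\tau\delta^m\ge\delta^i+d(x,y)$. Then $\mathbb P(y\notin Q_{m(y)})\lesssim\tau^\eta$, and
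\[
G(Q_i)\gtrsim\tau^\nu\int\frac{1_{Q_{m(y)}}(y)\,du(y)}{\Lambda(x,\delta^i+d(x,y))}.
\]
By Markov's inequality the integral is at least $\Gamma_i/2$ outside an event of probability $\lesssim\tau^\eta$. This proves \eqref{e:dev}.

The sequences $O_i$, $G(Q_i)$ and $\Gamma_i$ are nondecreasing, and $\Gamma_i\to0$ as $i\to-\infty$. Put $\Gamma=\Gamma_{k-r}$. For each integer $p\ge0$, the $i\le k-r$ with $2^{-p-1}\Gamma<\Gamma_i\le2^{-p}\Gamma$ form a finite interval. Apply \eqref{e:dev} at its endpoints with $\Theta_p=(r/2)^{1/2}2^{p\eps/2}$. Outside an event of total probability $\lesssim r^{-\eta/2\nu}$, every $i$ in the $p$th interval satisfies
\[
O_i\le\Theta_p2^{-p}\Gamma,\qquad G(Q_i)\ge2^{-p-1}\Gamma/\Theta_p .
\]
In particular $G(J^*)\ge\Gamma/(2\Theta_0)$. Since $(1+\eps/2)(1-\eps)\le1-\eps/2$, these bounds give \eqref{e:g2}.
\end{proof}

Let $\|f\|_{L^2(u)}=\|g\|_{L^2(v)}=1$ and $0<\tau<1$. Put $\partial_k=\{x:\dist(x,Q_k(x)^c)\le\tau\delta^k\}$. Choose $k_0$ so that $\K$ vanishes for $d(x,y)>\tau\delta^{k_0}$. For $I\in\D_{k_0}$ we then have $T(uE_{k_0}f)=f_IT(1_Iu)$ on $I\setminus\partial_{k_0}$. Testing and \eqref{e:prob} give
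\[
\mathbb E|\langle T(uE_{k_0}f),g\rangle_v|\lesssim1+\tau^{\eta/2}\N_0.
\]
The pairing of $f-E_{k_0}f$ with $E'_{k_0}g$ is treated symmetrically.

Let $f_{\rm good}$ and $g_{\rm good}$ be the sums of the Haar projections over good cubes of generation at least $k_0$. By Lemma \ref{l:good} and independence, the remaining bad parts have expected norm $o(1)$ as $r\to\infty$. It therefore suffices to prove
\begin{equation}\label{e:goal}
\mathbb E|\langle T(uf_{\rm good}),g_{\rm good}\rangle_v|\le C_{r,\tau}+Cr\tau^{\eta/2}\N_0.
\end{equation}
Indeed, we then choose $r$ large, next $\tau$ small, and absorb all multiples of $\N_0$.

\section{Main Decomposition}

Write $f,g$ for the good parts. By a limiting argument we may assume that their Haar expansions are finite. By symmetry it is enough to treat $\sum_{i\le k}\langle T(uD_if),D'_kg\rangle_v$.

Suppose that $|F_J|\le|F|$ and that $F_J$ is supported at distance at least $\rho\ge C_0\delta^k$ from $J$. Since $\Delta_Jg$ has mean zero, \eqref{e:hold} and \eqref{e:ann} give
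\begin{equation}\label{e:far}
\sum_{J\in\D_k'}|\langle T(uF_J),\Delta_Jg\rangle_v|\lesssim(\delta^k/\rho)^{\kappa_0}\|F\|_{L^2(u)}\|D'_kg\|_{L^2(v)}.
\end{equation}

\subsection{Comparable scales and surgery}
Let $i\le k\le i+r$. Then $F=D_if$ is constant on the cubes of $\D_{k+1}$. For $J\in\D'_k$, let $\tilde J$ be the union of those cubes within distance $C_0l(J)$ of $J$. The sets $\tilde J$ have bounded overlap, and \eqref{e:far} handles $F1_{\tilde J^c}$. For $I\in\D_{k+1}$ and $x\in(J\cap I)\setminus\partial_{k+1}$,
\[
|T(uF1_{\tilde J})(x)|\lesssim|F_I\,T(1_Iu)(x)|+\int_{\tau\delta^{k+1}\le d(x,y)\le C\delta^k}\frac{|F(y)|\,du(y)}{\lambda(x,d(x,y))}.
\]
Here we use testing and \eqref{e:ann}, while on $\partial_{k+1}$ we use the norm of $T$. This gives
\[
|\langle T(uD_if),D'_kg\rangle_v|\lesssim\|D_if\|\big(C_\tau\|D_k'g\|+\N_0\|1_{\partial_{k+1}}D_k'g\|\big).
\]
Restoring the bad cubes only increases $|D_k'g|$, and makes it independent of $\D$. So \eqref{e:prob} gives $\mathbb E\sum_k\|1_{\partial_{k+1}}D_k'g\|^2\lesssim\tau^\eta$, and these terms obey \eqref{e:goal}.

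\subsection{The short range term}
From now on constants may depend on $r$. Let $k>i+r$. Each good $J\in\D_k'$ lies in one $I\in\D_{i+1}$. By \eqref{e:g1} and \eqref{e:far}, the pieces $1_{I^c}D_if$ contribute at most $C\delta^{(k-i)\kappa_0/2}\|D_if\|\|D'_kg\|$, which is summable. What remains is the sum over $S\in\D_{k_0}$ of
\begin{equation}\label{e:short}
\sum_{J\text{ good}}\ \sum_{J^*\subset I\subsetneq S}(f_I-f_{\hat I})\langle T(1_Iu),\Delta_Jg\rangle_v.
\end{equation}
We bound \eqref{e:short} by $C\|1_Sf\|(\sum_{J^*\subset S}\|\Delta_Jg\|^2)^{1/2}$ for each fixed pair of grids. This will prove \eqref{e:goal}.

Choose an orthonormal basis of the range of each $\Delta_J$ that occurs, and list all these functions as $h_j$. If $h_j$ belongs to $J$, put $x_j=x_J$, $t_j=l(J)$ and $w_j=v(J)^{1/2}$, and write $j\prec I$ when $J^*\subset I$. For every $c>0$,
\begin{equation}\label{e:w}
\sum_{j\prec I}w_j^2\,(t_j/l(I))^c\lesssim v(I).
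\end{equation}

In Section \ref{s:poly} we shall alter the coefficients in \eqref{e:short}, so we set them up abstractly. An \emph{array} on a tree $\G$ with top $S$ consists of vectors $\bb_I=(b_{j,I})_{j\prec I}\in\ell^2$ for $I\in\G$, extended by zero, and linear functionals $\xi_j$ on a finite dimensional space $V$. For $f$ on $S$, constant on the leaves of $\G$, define
\[
\Pi f=f_S\bb_S+\sum_{I\in\G,\ I\ne S}(f_I-f_{\hat I})\bb_I.
\]
Our task is to show $\|\Pi f\|_{\ell^2}\lesssim\|f\|_{L^2(u)}$ when $b_{j,I}=\langle T(1_Iu),h_j\rangle_v$. For $N\ne S$ and $j\prec N$ put
\[
k_{j,N}=b_{j,\hat N}-b_{j,N},\qquad\sigma_N=u(\hat N\setminus N)/\lambda(\hat N).
\]

\begin{definition}
An array is \emph{admissible} if there are $c>0$ and elements $\psi_{P,N}\in V$ such that
\begin{gather}
\|\bb_I\|^2\lesssim u(I),\tag{H1}\\
|k_{j,N}|\lesssim w_j(t_j/l(N))^c\sigma_N,\tag{H2}
\end{gather}
and, for all $P\subset R\subsetneq S$ in $\G$ and $j\prec P$,
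\begin{equation}
\sum_{R\subset N\subsetneq S}|k_{j,N}-\xi_j\psi_{P,N}|\lesssim w_j\Big(\frac{t_j}{l(P)}\Big)^c\min\Big\{l(P)^\kappa\sqrt{G(R)G(P)},\ \frac{\lambda(P)}{v(P)}\Big\}.\tag{H3}
\end{equation}
\end{definition}

Write $\xi p=(\xi_jp)_j$. If $Q\in\G$ is not a leaf, let $B_Q(p)=\sum_h\langle\Pi h,\xi p\rangle^2$, where $h$ runs over an orthonormal basis of the range of $\Delta_Q$ in $L^2(u)$. For leaves put $B_Q=0$. The \emph{polynomial testing condition} is
\begin{equation}
\sum_{Q\subset I}B_Q(p)\lesssim M_I(p),\qquad I\in\G,\ p\in V.\tag{H4}
\end{equation}

\begin{proposition}\label{p:A}
An admissible array satisfying \textup{(H4)} has $\|\Pi\|\lesssim1$. The bound depends on the array only through $c$, $\dim V$ and the constants in \textup{(H1)--(H4)}.
\end{proposition}

This is proved in Sections \ref{s:stop}--\ref{s:para}.

\begin{proof}[Proof of Theorem \ref{t:1}]
Take $b_{j,I}=\langle T(1_Iu),h_j\rangle_v$ and $V=\{0\}$, so that (H4) is vacuous. Testing and Bessel's inequality give (H1). By \eqref{e:hold},
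\[
|k_{j,N}|\lesssim w_jt_j^\kappa\int_{\hat N\setminus N}\frac{du(y)}{\Lambda(x_j,d(x_j,y))}.
\]
By \eqref{e:g1} and $\eps\nu\le\kappa/2$, this gives (H2) with $c=\kappa/2$. It also bounds the left side of (H3) by $Cw_jt_j^\kappa O$, where $O$ is the same integral over $R^c$. By \eqref{e:g2} and \eqref{e:G},
\[
O\lesssim(l(P)/t_j)^{\eps\nu}G(R)^{1-\eps}G(P)^\eps\le(l(P)/t_j)^{\kappa/2}\sqrt{G(R)G(P)}.
\]
By \eqref{e:g1} for $P$, we also have $O\lesssim(l(P)/t_j)^{\kappa/2}l(P)^{-\kappa}K(P,1_{P^c}u)$, and $K(P,1_{P^c}u)\le\lambda(P)/v(P)$. So (H3) holds, and Proposition \ref{p:A} applies.
\end{proof}

\section{Stopping Cubes and Corona Decompositions}\label{s:stop}

Fix an admissible array. We may assume $u(S)>0$. Define the coronas and the stopping cubes by
\[
\cC_m=\{Q\in\G:2^m<G(Q)\le2^{m+1}\},\qquad\cR_m=\{\text{maximal }R\in\G\text{ with }G(R)>2^m\}.
\]
We use only $m\ge m_0$, where $S\in\cC_{m_0}$. Thus $\cR_{m_0}=\{S\}$, and $G(\hat R)\le2^m$ for $R\in\cR_m$ when $m>m_0$. Decompose $f$ orthogonally as
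\[
f=f_S+\sum_m\varphi_m,\qquad\varphi_m=\sum_{I\in\G:\ \hat I\in\cC_m}(f_I-f_{\hat I})1_I.
\]
The function $\varphi_m$ is supported on the cubes of $\cR_m$, has mean zero on each, and is constant on each cube of $\cR_{m+1}$.

For $z\in\ell^2$ let $z|_R$ be its restriction to $\{j\prec R\}$. Let $Z_m$ be the orthogonal projection onto
\[
\Big\{z:\ z=\sum_{R\in\cR_m}z|_R,\quad z|_R\perp\xi V\text{ for each }R\in\cR_m\Big\}.
\]
These spaces decrease with $m$ and are eventually zero. Hence the $Y_m=Z_m-Z_{m+1}$ are mutually orthogonal projections. They are corona versions of the weighted Alpert projections of \cite{RSW}. For $m'\ge m$, the projection $Z_{m'}$ commutes with restriction to any $R\in\cR_m$.

Put $\mathbf e_m=\sum_{R\in\cR_{m+1}}(\varphi_m)_R\,\bb_S|_R$. Then $\Pi f=f_S\bb_S+\mathbf A_1+\mathbf A_2+\mathbf A_3+\mathbf A_4$, where
\begin{align*}
\mathbf A_1&=\sum_m(Y_m+Y_{m+1})\Pi\varphi_m,&\mathbf A_2&=\sum_{i\ge2}\sum_mY_{m+i}(\Pi\varphi_m-\mathbf e_m),\\
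\mathbf A_3&=\sum_{i\ge2}\sum_mY_{m+i}\mathbf e_m,&\mathbf A_4&=\sum_m(1-Z_m)\Pi\varphi_m.
\end{align*}
The term $f_S\bb_S$ is controlled by (H1). The next section bounds the local term $\mathbf A_1$ and the stopping term $\mathbf A_2$. Section \ref{s:para} bounds the paraproducts $\mathbf A_3$ and $\mathbf A_4$.

\section{The Carleson Measure Estimates}

Put $\alpha(Q)=\sum_{\hat N=Q}\sigma_N^2v(N)$. The following lemma replaces the pivotal condition.

\begin{lemma}\label{l:key}
For every $m$ and $\varphi$ we have $\sum_{Q\in\cC_m}\alpha(Q)\varphi_Q^2\lesssim\|\varphi\|_{L^2(u)}^2$. In particular $\sum_{Q\in\cC_m,\,Q\subset I}\alpha(Q)\lesssim u(I)$.
\end{lemma}

\begin{proof}
The $A_2$ condition on the children of $Q$ gives $\alpha(Q)\lesssim u(Q)$. Trivially $\alpha(Q)\le u(Q)^2v(Q)/\lambda(Q)^2$. So \eqref{e:G} and the $A_2$ condition on $Q$ give
\[
\alpha(Q)G(Q)\lesssim u(Q)\gamma(Q)+\frac{u(Q)^2}{l(Q)^\kappa\lambda(Q)^2}\,v(Q)K(Q,1_{Q^c}u)\lesssim u(Q)\gamma(Q).
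\]
The sum in the lemma is therefore at most $C2^{-m}\int\varphi^2\sum_{Q\in\cC_m}\gamma(Q)1_Q\,du$. By the definition of $G$, the inner sum is at most $2^{m+1}$.
\end{proof}

\begin{lemma}\label{l:local}
We have $\|\Pi\varphi_m\|\lesssim\|\varphi_m\|$. Consequently $\|\mathbf A_1\|\lesssim\|f\|$.
\end{lemma}

\begin{proof}
By (H2), Cauchy--Schwarz in $N$, and \eqref{e:w}, any numbers $\theta_Q$ satisfy
\begin{equation}\label{e:schur}
\sum_j\Big(\sum_{N:\ j\prec N\subsetneq S}|\theta_{\hat N}k_{j,N}|\Big)^2\lesssim\sum_Q\theta_Q^2\alpha(Q).
\end{equation}
Let $\varphi=\varphi_m$. Let $I_j$ be the smallest $I\in\G$ with $j\prec I$ and $\hat I\in\cC_m$. If there is none, then $(\Pi\varphi)_j=0$. Otherwise, summation by parts gives
\[
(\Pi\varphi)_j=\varphi_{I_j}b_{j,I_j}+\sum_{N\supset I_j,\ \hat N\in\cC_m}\varphi_{\hat N}k_{j,N}.
\]
The second term is controlled by \eqref{e:schur} and Lemma \ref{l:key}.

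For the first term, by Carleson embedding we need $\sum_{j:I_j\subset I}b_{j,I_j}^2\lesssim u(I)$. Passing to the maximal cubes $I_j\subset I$, we may assume $\hat I\in\cC_m$. Then $b_{j,I_j}=b_{j,I}-\sum_{I_j\subset N\subsetneq I}k_{j,N}$, and each $\hat N$ here lies in $\cC_m$ and in $I$. Now use (H1), \eqref{e:schur} and Lemma \ref{l:key}. The bound on $\mathbf A_1$ follows by orthogonality.
\end{proof}

\begin{lemma}\label{l:decay}
Let $R\in\G\setminus\{S\}$ satisfy $G(\hat R)\le2^m$, and let $|\theta_N|\le1$. Put $z=\big(\sum_{R\subset N\subsetneq S}\theta_Nk_{j,N}\big)_{j\prec R}$. Then $\|Z_{m+i}z\|^2\lesssim2^{-i/2}u(R)$ for $i\ge1$.
\end{lemma}

\begin{proof}
Every $P\in\cR_{m+i}$ that meets $R$ is contained in $R$, and $G(R)\lesssim2^{-i}G(P)$. The norm of $(Z_{m+i}z)|_P$ is the distance from $z|_P$ to $(\xi V)|_P$. Let $\Omega_P$ be the minimum in (H3). By (H3) and \eqref{e:w}, $\|Z_{m+i}z\|^2\lesssim\sum_Pv(P)\Omega_P^2$. Bounding $\Omega_P^2$ by the square of its first entry, or by the product of its two entries, gives
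\begin{equation}\label{e:Om}
v(P)\Omega_P^2\lesssim2^{-i/2}\min\big\{v(P)l(P)^{2\kappa}G(P)^2,\ \lambda(P)l(P)^\kappa G(P)\big\}.
\end{equation}

Let $P'\supset P$ be the largest cube with $G(P')>2^{m+i-1}$. Then $P'\subset R$ and $G(P)\le2\sum_{P\subset Q\subset P'}\gamma(Q)$. Split each $Q$ into $P$ and the sets $\hat N\setminus N$, and sum the geometric series. This yields
\[
G(P)\lesssim\gamma(P)+\sum_{P\subset N\subsetneq P'}l(N)^{-\kappa}\sigma_N .
\]
If $\gamma(P)$ is the larger of these two terms, use the second entry in \eqref{e:Om}. Otherwise use the first entry and Cauchy--Schwarz. In both cases
\[
v(P)\Omega_P^2\lesssim2^{-i/2}\Big(u(P)+v(P)\sum_{P\subset N\subsetneq P'}\sigma_N^2\Big).
\]
Each $\hat N$ here lies in $\cC_{m+i-1}$ and in $R$. Sum over the disjoint cubes $P$ and apply Lemma \ref{l:key}.
\end{proof}

We can now bound $\mathbf A_2$. For $j\prec R\in\cR_{m+1}$, summation by parts gives
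\[
(\Pi\varphi_m-\mathbf e_m)_j=\sum_{R\subset N\subsetneq S}\big((\varphi_m)_{\hat N}-(\varphi_m)_R\big)k_{j,N}.
\]
Since $G(\hat R)\le2^{m+1}$, Lemma \ref{l:decay} and Doob's inequality give, for $i\ge2$,
\[
\|Y_{m+i}(\Pi\varphi_m-\mathbf e_m)\|^2\lesssim2^{-i/2}\sum_{R\in\cR_{m+1}}u(R)\sup_{N\supset R}|(\varphi_m)_N|^2\lesssim2^{-i/2}\|\varphi_m\|^2.
\]
For fixed $i$ these vectors are orthogonal in $m$. Hence $\|\mathbf A_2\|\lesssim\sum_i2^{-i/4}\|f\|\lesssim\|f\|$.

\section{The Paraproduct Terms}\label{s:para}

\subsection{The term $\mathbf A_3$}
On $R\in\cR_k$ we have $\sum_{m<k}\varphi_m=f_R-f_S$. Collecting the terms with $m+i=k+1$, we obtain the orthogonal sum
\[
\mathbf A_3=\sum_{k>m_0}\sum_{R\in\cR_k}(f_R-f_S)\,Y_{k+1}(\bb_S|_R).
\]
We check the Carleson condition. Let $I\ne S$, and let $m$ be least with $G(\hat I)\le2^m$. If $R\in\cR_k$ lies in $I$, then $G(\hat I)\le G(\hat R)\le2^k$, so $k\ge m$. Therefore
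\[
\sum_k\sum_{R\in\cR_k,\ R\subset I}\|Y_{k+1}(\bb_S|_R)\|^2\le\|Z_{m+1}(\bb_S|_I)\|^2\lesssim u(I).
\]
The last step uses $b_{j,S}=b_{j,I}+\sum_{I\subset N\subsetneq S}k_{j,N}$, (H1) and Lemma \ref{l:decay}. For $I=S$, sum over its children. Carleson embedding now gives $\|\mathbf A_3\|\lesssim\|f\|$.

\subsection{The term $\mathbf A_4$}
This term vanishes when $V=\{0\}$. In general, let $z\in\ell^2$ and let $p_R$ be as in Lemma \ref{l:CT}. For $R\in\cR_m$ we have $((1-Z_m)z)|_R=(\xi p_R)|_R$. Also $1_R\varphi_m=0$ unless $R\in\cC_m$. For $R\in\cR_m\cap\cC_m$ put $\mathfrak q_R=\sum_{Q\in\cC_m,\,Q\subset R}B_Q$, and put $\mathfrak q_R=0$ for all other cubes. Then
\[
|\langle\mathbf A_4,z\rangle|=\Big|\sum_m\sum_{R\in\cR_m}\langle\Pi(1_R\varphi_m),\xi p_R\rangle\Big|\le\|f\|\Big(\sum_R\mathfrak q_R(p_R)\Big)^{1/2}.
\]
By (H4), $\sum_{R\subset I}\mathfrak q_R\lesssim M_I$. Lemma \ref{l:CT} gives $\|\mathbf A_4\|\lesssim\|f\|$. This proves Proposition \ref{p:A}, and with it Theorem \ref{t:1}.

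\section{Smooth Kernels and Polynomial Testing}\label{s:poly}

We now prove Theorem \ref{t:2}. Let $V$ be the space of polynomials of degree less than $L$, modulo constants, with the norms $\|p\|_Q=l(Q)\sup_Q|\nabla p|$. The norms of a cube and its parent are comparable, and $\|p\|_Q\le(l(Q)/l(N))\|p\|_N$ for $Q\subset N$.

\subsection{Taylor arrays}
Let $\Phi_N=T(1_{\hat N\setminus N}u)$. For $j\prec P\subset N$, let $\psi_{j,N}$ and $\psi_{P,N}$ be its Taylor polynomials of degree $L-1$ at $x_j$ and at $x_P$. Put $\rho_{j,N}=\langle\Phi_N-\psi_{j,N},h_j\rangle_v$. These objects stay fixed from now on.

By \eqref{e:g1}, on the cube supporting $h_j$ we have
\[
|\nabla^k\Phi_N|\lesssim l(N)^{-k}(l(N)/t_j)^{\eps'}\sigma_N,\qquad k\le L.
\]
The same bound holds on the segment $[x_j,x_P]$. Indeed, $\dist(\cdot,N^c)$ is concave on $N$, and $\dist(x_P,N^c)\ge l(P)/2$ implies $\dist(x_P,N^c)\gtrsim\dist(x_j,N^c)$. Since $L-\eps'\ge s$, Taylor's theorem gives
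\begin{gather}
\|\psi_{j,N}\|_N\lesssim(l(N)/t_j)^{\eps'}\sigma_N,\qquad|\rho_{j,N}|\lesssim w_j(t_j/l(N))^s\sigma_N,\label{e:t1}\\
\|\psi_{j,N}-\psi_{P,N}\|_P\lesssim(l(P)/t_j)^{\eps'}(l(P)/l(N))^s\sigma_N.\label{e:t2}
\end{gather}

\begin{definition}
A \emph{Taylor array} on $\G$ is an array satisfying (H1) and
\begin{align}
|\xi_jp|&\lesssim w_j(t_j/l(I))\|p\|_I&&(j\prec I\in\G,\ p\in V),\label{e:X}\\
k_{j,N}&=\xi_j\psi_{j,N}+\rho_{j,N}&&(j\prec N\in\G\setminus\{S\}).\label{e:K}
\end{align}
\end{definition}

The choice $b_{j,I}=\langle T(1_Iu),h_j\rangle_v$, $\xi_jp=\langle p,h_j\rangle_v$ is a Taylor array. So Theorem \ref{t:2} follows from the next proposition.

\begin{proposition}\label{p:B}
Every Taylor array has $\|\Pi\|\lesssim1$. The bound depends on the array only through the constants in \textup{(H1)} and \eqref{e:X}.
\end{proposition}

Every Taylor array is admissible with $c=\min(s,3/4)$. Indeed, (H2) follows from \eqref{e:t1}. From \eqref{e:t1} and \eqref{e:t2} we also get
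\[
|k_{j,N}-\xi_j\psi_{P,N}|\lesssim w_j(t_j/l(P))^c\,l(P)^s\,l(N)^{-s}\sigma_N .
\]
The sum of $l(N)^{-s}\sigma_N$ over $N\supset R$ is at most $CG(R)$. By the $A_2$ condition on $P$, it is also at most $C/v(P)$. This gives (H3). It remains to prove (H4), for which we need two lemmas.

\subsection{Two lemmas}
The first deals with common point masses. Put $H(Q)=u(Q)v(Q)/l(Q)^{2s}$, and call $Q$ \emph{heavy} if $H(Q)>H_0$, a large constant.

\begin{lemma}\label{l:heavy}
The sequence $\alpha(Q)$, restricted to heavy cubes, is Carleson.
\end{lemma}

\begin{proof}
Let $Q_0$ be heavy, and let $Q_1$ be its child of largest $v$-measure. The two $A_2$ conditions on $Q_1$ give first $u(Q_0\setminus Q_1)\lesssim u(Q_0)/H(Q_0)$ and then $v(Q_0\setminus Q_1)\lesssim v(Q_0)/H(Q_0)$. For $H_0$ large it follows that $H(Q_1)\ge2^sH(Q_0)$. Iterating, we get a chain of heavy cubes $Q_i$, and $u(Q_i)\ge u(Q_0)/2$ for all $i$ if $H_0$ is large. Moreover,
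\[
\alpha(Q_i)\lesssim u(Q_i\setminus Q_{i+1})+u(Q_0)^2\,v(Q_i\setminus Q_{i+1})/l(Q_i)^{2s}.
\]
The $A_2$ condition on $Q_k$ then gives $\sum_{i<k}\alpha(Q_i)\lesssim u(Q_0)$ for every $k$. All other heavy subcubes of $Q_0$ lie in $Q_0\setminus\bigcap_iQ_i$, which has measure at most $u(Q_0)/2$. Repeat the argument with the maximal ones, and sum the geometric series.
\end{proof}

Let $U\subset V$ be a subspace, let $q\notin U$, and put $|q|_N=\inf_{p\in U}\|q+p\|_N$. Call a pair $Q\subset F$ \emph{coherent} if there is a linear functional $\pi$ on $V$ with
\begin{equation}\label{e:coh}
\pi|_U=0,\qquad\pi q=1,\qquad|\pi p|\le C_*\|p\|_N/|q|_N\quad(p\in V,\ Q\subset N\subset F).
\end{equation}

\begin{lemma}\label{l:coh}
There are $C_*$ and $n_*$, depending only on $n$ and $L$, with the following property. For each $x$, the half-line $(0,\infty)$ splits into at most $n_*$ intervals such that $Q\subset F$ is coherent whenever $x\in Q$ and $l(Q),l(F)$ lie in the same interval.
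\end{lemma}

\begin{proof}
Write $\pi p=\sum_{0<|\beta|<L}y_\beta\partial^\beta p(x)$. The first two conditions in \eqref{e:coh} define an affine set $E$ of vectors $y$. If $x\in N$ and $l(N)=t$, the norm of $\pi$ dual to $\|\cdot\|_N$ is comparable to the cost $\sum_\beta|y_\beta|t^{-|\beta|}$. By Hahn--Banach, the least cost on $E$ is comparable to $1/|q|_N$.

A minimizer of minimal support is the only point of $E$ with that support. Otherwise the cost would be locally affine, hence constant, on a line through it in $E$, and we could move along that line until a coordinate vanished. So for every $t$ there is a minimizer in a fixed list of at most $2^{\dim V}$ vectors. Their costs are polynomials in $1/t$ of degree less than $L$. The distinct ones cross at boundedly many points, and between these points one vector stays optimal.
\end{proof}

\subsection{Proof of Proposition \ref{p:B}}
Suppose that all the $\xi_j$ vanish on a subspace $U$. We induct on the codimension of $U$, for all trees and all values of the constants at once. There are at most $\dim V$ steps. By Proposition \ref{p:A} it is enough to prove (H4). This is trivial for $p\in U$, which settles the case $U=V$.

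Fix $q\notin U$ and $I\in\G$. Put
\[
M_Q=M_Q(q),\qquad W_Q=v(Q)|q|_Q^2,\qquad\zeta_Q=M_Q/W_Q,
\]
with $0/0=0$. By \eqref{e:X} and \eqref{e:w}, $\sum_{j\prec Q}|\xi_jq|^2\,l(Q)/t_j\lesssim W_Q$. Hence $\zeta_Q\lesssim1$. Since $\eps'\le1/4$, Cauchy--Schwarz also gives
\begin{equation}\label{e:MW}
\sum_{j\prec Q}|\xi_jq|^2(l(Q)/t_j)^{2\eps'}\lesssim(M_QW_Q)^{1/2}=\zeta_Q^{1/2}W_Q.
\end{equation}
Next, $\sum_{Q\subset N}W_Q\lesssim W_N$, and $M$ is superadditive. Passing to maximal cubes therefore gives $\sum_{Q\subset F,\,\zeta_Q>y}W_Q\lesssim M_F/y$. Integrating against $y^{1/4}dy$ over $0<y\lesssim1$, we obtain
\begin{equation}\label{e:zeta}
\sum_{Q\in\G,\ Q\subset F}\zeta_Q^{1/4}M_Q\le C_2M_F\qquad(F\in\G).
\end{equation}

\emph{Step 1: a second corona decomposition.} Start a family $\mathcal F$ with $I$. The stopping children of $F\in\mathcal F$ are the maximal $Q\in\G$, $Q\subsetneq F$, such that
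\[
\text{(i)}\ \ \sum_{Q\subset N\subset F}\zeta_N^{1/4}>2C_2,\qquad\text{or}\qquad\text{(ii)}\ \ Q\subset F\text{ is not coherent}.
\]
Add them to $\mathcal F$ and repeat. By \eqref{e:zeta}, the children of type (i) satisfy $\sum M_Q\le M_F/2$. By Lemma \ref{l:coh} with $x=x_j$, each $j$ satisfies $j\prec Q$ for at most $n_*$ stopping cubes of type (ii). Hence
\begin{equation}\label{e:pack}
\sum_{F\in\mathcal F}M_F\le2(1+n_*)M_I.
\end{equation}

Let $\G_F$ be the tree of those $Q\in\G$, $Q\subset F$, that are not strictly inside a stopping child of $F$. Let $\Pi_F$ be the operator of our array restricted to $\G_F$. We shall show that $\|\Pi_F\|\lesssim1$. Bessel's inequality then bounds the sum of $B_Q(q)$ over the non-leaves of $\G_F$ by $CM_F$. Every non-leaf $Q\subset I$ of $\G$ is a non-leaf of one $\G_F$, so \eqref{e:pack} gives (H4).

\emph{Step 2: removing $q$.} Fix $F\in\mathcal F$. All cubes below belong to $\G_F$. By rule (i) and $\zeta_Q\lesssim1$,
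\begin{equation}\label{e:chain}
\sum_{Q\in\G_F}\zeta_Q^{1/4}1_Q\lesssim1.
\end{equation}
For $j\prec F$, take the smallest $Q$ with $j\prec Q$ that is not a stopping child of $F$. The pair $Q\subset F$ is coherent. Let $\pi_j$ be its functional. Since parent and child have comparable norms, $|\pi_jp|\lesssim\|p\|_N/|q|_N$ for all $N\in\G_F$ with $j\prec N$. Define
\[
\xi_j'=\xi_j-(\xi_jq)\pi_j,\qquad e_{j,N}=(\xi_jq)\,\pi_j\psi_{j,N},\qquad b'_{j,R}=b_{j,R}-\sum_{N:\ j\prec N\subsetneq R}e_{j,N}.
\]
The new array satisfies \eqref{e:X}, because $|\xi_jq|\lesssim w_j(t_j/l(N))|q|_N$. It satisfies \eqref{e:K}, because $k'_{j,N}=k_{j,N}-e_{j,N}=\xi_j'\psi_{j,N}+\rho_{j,N}$. Its functionals vanish on $U+\R q$. Its operator $\Pi'$ obeys
\begin{equation}\label{e:diff}
(\Pi_Ff-\Pi'f)_j=\sum_{N:\ j\prec N\subsetneq F}f_{\hat N}\,e_{j,N}.
\end{equation}

\emph{Step 3: the removed part is bounded.} By \eqref{e:t1} and \eqref{e:MW}, for both $N'=N$ and $N'=\hat N$,
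\[
\sum_{j\prec N}e_{j,N}^2\lesssim\sigma_N^2\,v(N')\,\zeta_{N'}^{1/2}.
\]
Apply Cauchy--Schwarz in $N$ with the weights $\zeta_N^{1/4}+\zeta_{\hat N}^{1/4}$, whose sum along any chain is bounded by \eqref{e:chain}. For any numbers $\theta_Q$ this gives
\begin{equation}\label{e:rem}
\sum_j\Big(\sum_{N:\ j\prec N\subsetneq F}|\theta_{\hat N}e_{j,N}|\Big)^2\lesssim\sum_{Q\in\G_F}\theta_Q^2\min\big\{\alpha(Q),\ H(Q)\zeta_Q^{1/4}u(Q)\big\}.
\end{equation}
The minima form a Carleson sequence, by Lemma \ref{l:heavy} on heavy cubes and by \eqref{e:chain} on the others.

Taking $\theta_Q=1$ for $Q\subset R$ and $\theta_Q=0$ otherwise, we get $\|\bb_R-\bb'_R\|^2\lesssim u(R)$. So the new array satisfies (H1) and is a Taylor array. Its constants do not depend on $q$, $I$ or $F$. By the induction hypothesis, $\|\Pi'\|\lesssim1$. Taking $\theta_Q=f_Q$ in \eqref{e:rem} and using \eqref{e:diff}, we get $\|\Pi_F-\Pi'\|\lesssim1$. Hence $\|\Pi_F\|\lesssim1$. This proves Proposition \ref{p:B} and Theorem \ref{t:2}. \qed

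\section{Appendix: Sharpness of the Tail}

We prove Theorem \ref{t:3}. Here $K$ and $\A$ have tail $\kappa'$ and no holes. Fix $\varrho<1/2$ with $\varrho^{\kappa'}<2\varrho$, a large integer $M$, and $\theta=1/36$.

We construct \emph{blocks} $(u,v,\K,g)$ on $[0,1]$ with these properties:
\begin{itemize}
\item $u$ and $v$ have bounded densities, $g$ is Lipschitz on $\R$, and $u(\R)=\|g\|_{L^2(v)}=1$;
\item $\int_I|T(1_Iu)|^2dv\le u(I)$ for every interval $I$, where $T$ is untruncated;
\item $v$ lives on finitely many disjoint intervals, called cells, and has constant density on each;
\item on each cell, $g$ and every $\K(\cdot,y)$ are nonnegative multiples of $\sin2\pi Mx$ rescaled to that cell.
\end{itemize}
The first block has $u=v=dx$, $\K=0$ and $g=\sqrt2\sin(2\pi Mx)1_{[0,1]}$. Each step will increase $\|T^*(gv)\|^2_{L^2(u)}$ by at least $\theta/64$.

\emph{The step.} Let $k$ be large, and define $\tau$ by $k\tau^{1+\kappa}=C_g$, where $C_g$ is a large constant depending on the old block. Consider the symmetric Cantor construction with ratio $\varrho$. Let $\mu_0$ be the uniform probability measure on generation $k+2$, and let $N$ run over the intervals of generations $0,\dots,k-1$. Let $E_N$ be the interval concentric with $N$ of length $\tau|N|$, and put $m_N=\theta\mu_0(N)/k$.

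Transplant the old block affinely to $E_N$, multiplying $u,v,\K,g$ by $m_N$, $|E_N|^2/m_N$, $1/|E_N|$ and $m_N/|E_N|$ respectively. The result $(u_N,v_N,\K_N,g_N)$ has the same norm, testing and $A_2$ constants as before, and $\|g_N\|_{L^2(v_N)}^2=m_N$. Let $0\le\chi_N\le1$ be a fixed Lipschitz bump rescaled to $N$. It equals $1$ on the second Cantor interval from the left three generations below $N$, and vanishes outside that interval and its two adjacent gaps. Put
\[
\tilde u=\mu_0+\sum_Nu_N,\quad\tilde v=\sum_Nv_N,\quad\tilde g=\sum_Ng_N,\quad\tilde\K=\sum_N\Big(\K_N+\frac{g_N(x)\chi_N(y)}{\mu_0(N)}\Big).
\]
At the end we divide $\tilde u$ and multiply $\tilde v$ by $1+\theta$, and normalize $\tilde g$. This changes none of the constants or ratios below.

\emph{Kernel bounds.} The new piece indexed by $N$ lives where $|x-y|\approx|N|$. For $C_g$ large it is bounded by $|N|^{-1}$ and has $\kappa$-H\"older seminorms at most $|N|^{-1-\kappa}$. For fixed $x$, the pieces from different steps have geometrically decreasing scales. So the kernel constants are independent of $M$ and of the number of steps. The sum of the new pieces is dominated by $C\tau^\kappa$ times the Hardy--Littlewood maximal operator. Thus the $L^2(dx)$ norm increases by $o(1)$ as $k\to\infty$.

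\emph{Growth.} All contributions to $\tilde T^*(\tilde g\tilde v)$ are nonnegative. Its $\mu_0$-integral is at least $\sum_Nm_N/8=\theta/8$, and $\|\tilde g\|^2=\theta$. So $\|T^*(gv)\|^2/\|g\|^2$ increases by at least $\theta/64$.

\emph{Forward testing.} If $I$ misses $E_N$ or $\{\chi_N>0\}$, then $E_N$ contributes at most $u_N(I)$ to the testing integral. Otherwise it contributes at most $9m_N$, because $\tilde u(N)\le2\mu_0(N)$. In that case $I$ contains a grandchild of $N$, so these contributions total at most $36\theta\mu_0(I)=\mu_0(I)$. Hence the testing inequality persists.

\emph{The $A_2$ constant.} In this paragraph constants may depend on the old block, but not on $k$. Let $D(t)=(2\varrho)^{-i}$ for $t\approx\varrho^i$, $0\le i\le k$, extended as a constant on each side. For $x\in\operatorname{supp}\mu_0$ and $t>0$ we have $\tilde u(B(x,t))\lesssim tD(t)$ and $\tilde v(B(x,t))\lesssim\tau^{1-\kappa}t/D(t)$. Since $\varrho^{\kappa'}<2\varrho$, every $I$ with $\dist(I,\operatorname{supp}\mu_0)\lesssim|I|$ satisfies
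\[
K(I,\tilde u)\lesssim D(|I|),\qquad K(I,\tilde v)\lesssim\tau^{1-\kappa}/D(|I|).
\]
Such intervals contribute $O(\tau^{1-\kappa})$.

Any other $I$ carrying mass meets one $E_N$ and lies well inside the gap of $N$. The densities of $u_N$ and $v_N$ are $O(\tau^\kappa D(|N|))$ and $O(\tau^{-\kappa}/D(|N|))$. Hence
\[
\frac{v_N(I)}{|I|}K(I,\tilde u-u_N)\lesssim\tau^{-\kappa}\min\Big(1,\frac{\tau|N|}{|I|}\Big)\Big(\frac{|I|}{|N|}\Big)^{\kappa'}\le\tau^{\kappa'-\kappa},\qquad\frac{u_N(I)}{|I|}K(I,\tilde v-v_N)\lesssim\tau.
\]
So $\A$ also increases by $o(1)$.

\emph{Conclusion.} Taking $k$ large enough at each step, we obtain blocks with $\N$ finite but arbitrarily large, while $\A$ and the $L^2(dx)$ norm stay bounded independently of $M$. By the sign condition, forward testing holds for every truncation.

By \eqref{e:ann}, each truncation is within $O(1)$ in norm of a sum $T'$ of some of the pieces. The range of $T'$ lies in the span of the sines on the cells. The projection of $1_I$ onto this span has norm $\lesssim M^{-1/2}v(I)^{1/2}$. Thus $\T\lesssim1+M^{-1/2}\N$. Letting $M$ and $\N$ tend to infinity proves Theorem \ref{t:3}. \qed

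\end{document}
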